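# Plasma echoes and the kinetic limit of a mean-field plasma on the torus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a tagged particle among $N$ others on $\mathbb T^d$, at thermal equilibrium, with mean-field forces and a Langevin friction $\kappa/N$ of the order of the collision frequency. For every $\kappa>0$ we prove that its velocity converges to a diffusion on the kinetic time scale $t\sim N$, and we construct the diffusion tensor. This tensor is not the one predicted by Lenard–Balescu theory: plasma echoes, excited by thermal fluctuations, change it at leading order in $N$. If the potential has three modes $q,q',q+q'$ on a common ray, the prediction fails for all $\kappa$ outside a discrete set.

The proof has three ingredients:

1. a sharp Landau damping estimate for correlations of all orders;
2. a truncation of the correlation hierarchy whose error is uniform in $N$;
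3. a scaling limit for echo diagrams, extended to weak friction by analyticity in $\kappa$.

## 1. Introduction

The theory of weakly collisional plasmas starts from a Vlasov equation with a small collision term. For Landau collisions of frequency $\nu$ on $\mathbb T^3$, Chaturvedi, Luk and Nguyen [CLN] and Bedrossian, Zhao and Zi [BZZ] proved that Landau damping [MV] persists and that spatial modes are dissipated on the time scale $\nu^{-1/3}$. A main obstacle in this theory is the plasma echo, by which a phase-mixed perturbation returns to the electric field.

In those works the collision term is an input. It should result from the $N$-body dynamics, with $\nu\sim1/N$. Its formal derivation [Le, Ba] assumes that thermal fluctuations, once phase mixed, never return. In this paper we determine the kinetic limit without this assumption, and we find that the assumption is false on the torus.

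Let $d\ge1$, $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$, and
$$\mathcal V(x)=\sum_{k\in\mathcal K}w_ke^{ik\cdot x},\qquad w_k=w_{-k}>0,$$
where $\mathcal K\subset\mathbb Z^d\setminus\{0\}$ is finite and symmetric. Set $w_k=0$ for $k\notin\mathcal K$. We consider the particles $i=0,\dots,N$ with
$$dx_i=v_i\,dt,\qquad dv_i=-\frac1N\sum_{j}\nabla\mathcal V(x_i-x_j)\,dt-\frac\kappa Nv_i\,dt+\sqrt{\frac{2\kappa}N}\,dB_i ,\tag{1.1}$$
where the $B_i$ are independent Brownian motions. The Gibbs measure at temperature $1$ is invariant, and $\mathbb E$ denotes its expectation. Let $\mu$ and $\mu_1$ be the standard Gaussian densities on $\mathbb R^d$ and $\mathbb R$.

Lenard–Balescu theory predicts that at times $t=N\tau$ the velocity density of particle $0$ solves
$$\partial_\tau f=\nabla\cdot\big((\kappa+A)(\nabla f+vf)\big)\tag{1.2}$$
with $A=A_{\rm LB}$. Here, with $\hat k=k/|k|$,
$$A_{\rm LB}(v)=\pi\sum_{k\in\mathcal K}\frac{k\otimes k}{|k|}\,\frac{w_k^2\,\mu_1(\hat k\cdot v)}{|\varepsilon_k(v)|^2},\qquad \varepsilon_k(v)=1+w_k\int_0^\infty s\,e^{-s^2/2-is\hat k\cdot v}\,ds .$$

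For $\kappa=0$ this conjecture is stated on the torus in [DS, DL]. Duerinckx and Saint-Raymond [DS] recovered the operator, applied to the initial datum, at times $N^r$ with $r<1/18$. They identified echo-type resonances as the obstruction to going further; see also [D].

The closest earlier work is that of Duerinckx and Le Bihan [DL]. They added a velocity diffusion of size $\kappa/N$ and reached $t\sim N$ for a model hierarchy truncated at a fixed order. Their model is unscreened and posed in the whole space, and beyond the first order it requires large dimension and large $\kappa$. Bodineau and Le Bris [BL] derived a linear Landau equation when the bath is an ideal gas. None of these works treats (1.1) on the kinetic time scale.

### 1.1. Main results

Write $\nabla=\nabla_v$ and $\nabla^*X=v\cdot X-\nabla\cdot X$. Let $\mathsf S^N_t$ be the Markov semigroup of (1.1). We regard functions of $v$ as functions of the tagged velocity $v_0$.

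**Theorem 1.1 (The kinetic limit).** *For every $\kappa>0$ there is a bounded measurable field $A_\kappa(v)$ of symmetric nonnegative matrices such that, with $\mathcal G_\kappa=-\nabla^*(\kappa+A_\kappa)\nabla$,*
$$\lim_{N\to\infty}\ \sup_{\tau\ge0}\ \mathbb E\big|\mathsf S^N_{N\tau}\varphi-e^{\tau\mathcal G_\kappa}\varphi\big|^2=0\qquad\text{for all }\varphi\in L^2(\mu).$$

Define the echo tensor
$$A_{\rm ec}(v)=2\pi^2\sum_{\substack{q,q'\in\mathcal K\\ \hat q=\hat q'}}(q\otimes q')\;w_qw_{q'}w_{q+q'}^2\;\frac{\mu_1(\hat q\cdot v)^2}{|\varepsilon_{q+q'}(v)|^2}\;\operatorname{Re}\frac1{\varepsilon_q(v)\overline{\varepsilon_{q'}(v)}} .\tag{1.3}$$

**Theorem 1.2 (The limit is not Lenard–Balescu).** *The map $\kappa\mapsto A_\kappa\in L^\infty$ extends holomorphically to $\operatorname{Re}\kappa>0$, and*
$$\big\|A_\kappa-A_{\rm LB}+\kappa^{-1}A_{\rm ec}\big\|_{L^\infty}\le C\kappa^{-2}\qquad(\kappa\ge1).\tag{1.4}$$
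*Suppose that $\mathcal K$ contains $q,q',q+q'$ with $\hat q=\hat q'$, where $q=q'$ is allowed. Then $A_\kappa\ne A_{\rm LB}$ for all $\kappa>0$ outside a bounded set that has no accumulation point in $(0,\infty)$.*

**Remark 1.3.** Suppose that the initial law has density $f^\circ(v_0)/\mu(v_0)\in L^2$ with respect to the Gibbs measure. By duality, the law of $v_0(N\tau)$ converges to the solution of (1.2) with $A=A_\kappa$. The Markov property then gives convergence of all finite-dimensional distributions.

**Remark 1.4.** No smallness of $\mathcal V$ is needed. Theorem 1.2 applies to $\cos x+\cos2x$ and to the Coulomb potential $w_k=|k|^{-2}\mathbf 1_{|k|\le\Lambda}$ for every $\Lambda\ge2$. The prediction fails for arbitrarily small values of $\kappa$.

**Remark 1.5.** We do not treat $\kappa=0$, and we do not prove that $A_\kappa-A_{\rm LB}$ stays away from zero as $\kappa\to0$. The tensor $A_\kappa$ is constructed as a limit, and we have no closed formula for it. For $d\ge2$, collinear pairs of wave vectors become rare in a large box, so Theorem 1.2 does not conflict with the predictions in infinite volume.

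**Remark 1.6.** The mechanism is related to Dupree's "clumps" [Du]: nearby particles feel nearly the same random field and so remain correlated. Laval and Pesme [LP] argued that mode coupling similarly modifies quasilinear diffusion. Those arguments are formal.

### 1.2. Notations

Set $\nu=\kappa/N$ and $T=N^{1/3}$. Constants $C,c$ depend only on $d$ and $\mathcal V$ unless indicated. We always take $N$ large, depending on $\kappa$ and on any fixed level of the hierarchy.

Let $z=(x,v)$ and $d\mathfrak m=(2\pi)^{-d}\mu\,dx\,dv$. The inner product $(\cdot,\cdot)$ of $L^2(\mathfrak m)$ is antilinear in the first slot. Let $\Pi f=\int f\,d\mathfrak m$, $\mathfrak h=\ker\Pi$, $e_{k,\eta}=e^{ik\cdot x+i\eta\cdot v}$, $e_k=e_{k,0}$ and $S=-\nabla^*\nabla$. Define
$$\Sigma=1-\sum_k\frac{w_k}{1+w_k}\,e_k(e_k,\cdot),\qquad \ell=\Sigma^{-1}v\cdot\nabla_x=v\cdot\nabla_x+\sum_kw_k\,e_k\,(e_k,ik\cdot\nabla\,\cdot).$$
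The linearized Vlasov operator $\ell$ is skew for $\langle f,g\rangle=(f,\Sigma g)$, and $\Sigma S=S\Sigma=S$.

A *kernel of level $m$* is a function $\Phi(z_0,\dots,z_m)\in L^2(\mathfrak m)\otimes\mathfrak h^{\otimes m}$. We call $z_1,\dots,z_m$ the bath variables. We use the inner product $\langle\cdot,\cdot\rangle$, with norm $\|\cdot\|$, that inserts $\Sigma$ in each bath variable. A subscript on an operator indicates the variable on which it acts. We write $S=\sum_aS_a$, $\|\Phi\|_1^2=\langle\Phi,(1-S)\Phi\rangle$ and $\|\nabla_a\Phi\|^2=-\langle\Phi,S_a\Phi\rangle$.

The space $\mathcal H_m$ consists of the kernels that are symmetric in the bath variables and invariant under simultaneous translation of all positions. Thus $\mathcal H_0=L^2(\mu)$. Functions of all $N+1$ particles are assumed to have the same two symmetries. For sequences of kernels, inner products and squared norms are summed over the levels.

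On $\mathcal H_m$ define
$$\mathcal A_0=v_0\cdot\nabla_{x_0}+\sum_{a=1}^m\ell_a,\qquad b_{a,q}=w_q\,\Pi_a^\perp e^{-iq\cdot x_a}\,iq\cdot\nabla_a,\qquad b_q=\sum_{a=0}^mb_{a,q},$$
where $\Pi_a^\perp=1-\Pi_a$ for $a\geq1$ and $\Pi_0^\perp=1$. Finally, set
$$\mathcal T\Phi=\sqrt{m+1}\,\operatorname{Sym}\sum_q(b_q\Phi)\otimes e_q\in\mathcal H_{m+1},\qquad \mathbb A=N\mathcal A_0+\sqrt N(\mathcal T-\mathcal T^*).$$
Note that $\|b_q\Phi\|\le C\sqrt{m+1}\,\|\Phi\|_1$.

Whenever we pair an equation with a kernel for which only $\|\cdot\|_1$ is known to be finite, we first truncate in $x$-frequency and then pass to the limit. This truncation commutes with $\mathcal A_0$, with $S$, and with the multipliers of Section 4.

## 2. Outline of the proof and main ideas

### 2.1. The echo

The following count is heuristic. A correlation between two particles is phase mixed, and after a time $t$ it has velocity frequency of order $t$. A third particle then changes its spatial frequency at a rate $t^2/N$. This can send the correlation back toward velocity frequency zero. Friction destroys correlations only at time $T$, and $\int_0^Tt^2\,dt/N\sim1$. So a fraction of order one comes back, and correlations of every order contribute to the limit.

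### 2.2. Closing the hierarchy

We expand in polynomials that are orthogonal for the Gibbs measure, in the spirit of the $L^2$ cumulant bounds of [BGS, DS]. The generator then becomes tridiagonal, with skew part close to $\mathbb A$.

The coupling between levels passes through a spatial density, which we estimate by a positive commutator, as in Kato's smoothing theory [K]. The estimate at level $m$ involves only the square root of the estimate at level $m+1$. A trivial bound at level $\log\log N$ therefore gives a sharp bound at every fixed level.

A cancellation between consecutive levels then improves the growth in $m$. This allows a logarithmic cutoff in $m$, as in the graded sector condition [SVY, HTV]. Here that condition fails for the friction alone, and Landau damping takes its place.

### 2.3. The limit of the truncated hierarchy

For a fixed truncation and large $\kappa$, the Neumann series converges, and each term has a scaling limit. The truncated resolvent is holomorphic and locally bounded for $\operatorname{Re}\kappa>0$, so Vitali's theorem extends the convergence to all $\kappa$. Analyticity in the molecular diffusivity is a familiar tool in homogenization [AM].

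## 3. The correlation hierarchy

The generator of (1.1) is $\mathcal A+\nu S$. In $L^2$ of the Gibbs measure, $\mathcal A$ is skew and $S$ is self-adjoint. For $\Phi\in\mathcal H_m$ let
$$U_m\Phi=(m!\,N^m)^{-1/2}\sum_{j_1,\dots,j_m\ge1\text{ distinct}}\Phi(z_0,z_{j_1},\dots,z_{j_m}).$$
Let $\mathcal P_m=\sum_{j\le m}U_j\mathcal H_j$, and let $W_m\Phi$ be the component of $U_m\Phi$ orthogonal to $\mathcal P_{m-1}$. Since $SU_m=U_mS$, we also have $SW_m=W_mS$.

Call a function *regular* if it lies in the domain of every power of $S$ and of $\Delta_x$. The projection onto $\mathcal P_m$ preserves regularity. Indeed, it commutes with $S$, and it equals $(\mathbf p\varrho\mathbf p)^{-1}\mathbf p\varrho$. Here $\varrho$ is the smooth positive density of the Gibbs measure with respect to $\mathfrak m^{\otimes(N+1)}$, and $\mathbf p$ is the projection for the product measure, which commutes with $\Delta_x$.

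Set $m_N=\lceil3\log\log N\rceil+2$ and $\beta_m=e^{C(m+1)^2}$, where $C$ may change from line to line. Then $\beta_m=N^{o(1)}$ for $m\le m_N$.

**Lemma 3.1.** *For $m\le m_N$,*
$$\mathbb E\big[\overline{W_m\Phi}\,W_m\Psi\big]=\langle\Phi,(1+G_m)\Psi\rangle,\qquad W_m\Phi=U_m\Phi+U_{m-1}E_m\Phi\mod\mathcal P_{m-2},$$
*where $G_m$ and $E_m$ commute with $S$ and have norm at most $\beta_mN^{-1/2}$.*

*Proof.* The density $\varrho$ is proportional to the average of $\prod_je^{i\theta(x_j)/\sqrt N}$ over a real centered Gaussian field $\theta$ with covariance $\mathcal V(x-y)$. Fix $\theta$ and integrate $\overline{U_m\Phi}\,U_{m'}\Psi$ against this product. Sorting by coinciding indices gives a sum over partial matchings of the bath variables of $\Phi$ with those of $\Psi$.

- In $z_0$ and in a matched pair, the weight is $1+O(N^{-1/2})$.
- In an unmatched variable the kernel has mean zero. We may replace the weight by $e^{i\theta/\sqrt N}-1=N^{-1/2}(i\theta+O(N^{-1/2}))$.
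- The remaining particles contribute $e^{-(\theta,\theta)/2}+O(N^{-1/2})$.

The powers of $N$ cancel, and the error constants are polynomials in $\|\theta\|_\infty$ of degree $O(1+m+m')$.

The leading terms are exactly those obtained by the following substitution. Replace $U_m$ by the normalized multiple Wiener–Itô integral $I_m$ of a white noise $\xi$ on $\mathfrak h$, and replace the product by $e^{i\xi(\theta)}$. Now average in $\theta$. The Gram operator of $(U_j)_{j\le m}$ is then within $\beta_mN^{-1/2}$, in operator norm, of the Gram operator of $(I_j)_{j\le m}$ under the Gaussian law tilted by $\exp(-\frac12\sum w_k|\xi(e_k)|^2)$.

The tilted law has covariance $\Sigma$. Its Wick polynomials are isometric on the spaces $\mathcal H_j$ and mutually orthogonal. The one of degree $j$ differs from $I_j$ only by terms of degrees $j-2,j-4,\dots$, which are contractions with the finite-rank kernel $\Sigma-1$. This triangular change of basis and its inverse are bounded by $\beta_m$. Stability of the Gram–Schmidt procedure gives both bounds. The commutation follows from $SU_m=U_mS$ and $SW_m=W_mS$. ∎

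For a function $h$ of all particles, put $\|h\|_1^2=\mathbb E[\bar h(1-S)h]$. Define $h_m\in\mathcal H_m$ by $\mathbb E[\bar h\,W_m\Phi]=\langle h_m,\Phi\rangle$. Lemma 3.1 gives $\sum_{m\le m_N}\|h_m\|_1^2\le2\|h\|_1^2$, and the same bound for the $L^2$ norms.

**Lemma 3.2.** *If $m<m_N$ and $\Phi\in\mathcal H_m$ is regular, then*
$$\big|N\,\mathbb E[\bar h\,\mathcal AW_m\Phi]-\langle(h_j),\mathbb A\Phi\rangle\big|\le\beta_m\|h\|_1\|\Phi\|.\tag{3.1}$$
*For $m=0$ the left side vanishes.*

*Proof.* Apply $\mathcal A$ to $U_m\Phi$. Consider the force exerted on a variable $z_a$ of $\Phi$ by a new particle. Its $\Pi_a^\perp$ part gives $N^{-1/2}U_{m+1}\mathcal T\Phi$. Its $\Pi_a$ part, for $a\geq1$, gives $(N-m)/N$ times the finite-rank part of $\ell_a$. Forces between the variables of $\Phi$ carry a factor $1/N$.

Combining this with Lemma 3.1, we obtain, modulo $\mathcal P_{m-1}$,
$$\mathcal AW_m\Phi=N^{-1/2}W_{m+1}\mathcal T\Phi+W_m\big(\mathcal A_0+N^{-1}D+N^{-1/2}(\mathcal TE_m-E_{m+1}\mathcal T)\big)\Phi .$$
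Here $D$ is of first order in $v$, and $\|D^*\Psi\|+\|\mathcal T^*\Psi\|\le\beta_m\|\Psi\|_1$. This accounts for levels $m$ and $m+1$ in (3.1).

Since $\mathcal A$ is skew and raises the level by at most one, $\mathcal AW_m\Phi$ is orthogonal to $\mathcal P_{m-2}$. The level $m-1$ component of $h$ is $W_{m-1}\tilde h$ with $\tilde h=(1+G_{m-1})^{-1}h_{m-1}$. Skewness and the preceding formula at level $m-1$ give
$$\mathbb E\big[\overline{W_{m-1}\tilde h}\;\mathcal AW_m\Phi\big]=-N^{-1/2}\langle\mathcal T\tilde h,(1+G_m)\Phi\rangle .$$
This identity extends from regular $\tilde h$ by continuity in $\|\cdot\|_1$, and (3.1) follows.

For $m=0$ we have $\mathcal A\Phi=N^{-1/2}U_1\mathcal T\Phi$ exactly. This is orthogonal to $\mathcal P_0$, because the mean force on particle $0$ vanishes. ∎

## 4. Linear estimates

### 4.1. The one-particle propagator

Let $P^0_t=e^{t(v\cdot\nabla_x+\nu S)}$ and $P_t=e^{t(\ell+\nu S)}$. The latter is a contraction. A direct computation gives
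$$P_t^0e_{k,\eta}=e^{-\nu\int_0^t|\eta(s)|^2ds}\,e_{k,\eta(t)},\qquad \dot\eta=k-\nu\eta,\quad\eta(0)=\eta.\tag{4.1}$$

If $\phi$ has $x$-frequency $k\neq0$, Duhamel's formula gives
$$P_t\phi=P^0_t\phi+\int_0^tj(s)P^0_{t-s}e_k\,ds,\qquad j=j^0+r_{k,\nu}*j^0,\qquad j^0(s)=w_k(e_k,ik\cdot\nabla P_s^0\phi).\tag{4.2}$$
Here $r_{k,\nu}$ is the resolvent of the Volterra kernel $w_k(e_k,ik\cdot\nabla P^0_se_k)$.

By (4.1), this kernel converges in $L^1(e^sds)$, as $\nu\to0$, to $-w_k|k|^2se^{-|k|^2s^2/2}$. The Maxwellian satisfies the Penrose condition for every $w_k\ge0$. By the Paley–Wiener theorem, $r_{k,\nu}\to r_k$ in $L^1(e^{cs}ds)$, and
$$|r_k(s)|\le Ce^{-cs},\qquad 1+\int_0^\infty r_k(s)e^{-isk\cdot v}ds=\frac1{\varepsilon_k(v)}.\tag{4.3}$$

**Lemma 4.1 (Enhanced dissipation).** *If $\kappa\ge1$ and $\phi$ has $x$-frequency $k\ne0$, then $\|P_t\phi\|\le Ce^{-ct/T}\|\phi\|$.*

*Proof.* Let $t\le1/\nu$ and $\alpha=k\nu^{-1}\tanh(\nu t/2)$. Checking on plane waves shows that on the mode $k$,
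$$P^0_t=\gamma\,e^{i\alpha\cdot v}e^{\nu tS}e^{i\alpha\cdot v},\qquad 0<\gamma\le e^{-c\nu t^3}.$$
This settles the case $w_k=0$.

Otherwise, use that plane waves are almost orthogonal: $(e_{k,\eta},e_{k,\eta'})=e^{-|\eta-\eta'|^2/2}$. It follows that $\|j^0\|_{L^2(0,t)}\le C\|\phi\|$. Applying this bound to $P^0_{t/4}\phi$ gives
$$\|j\|_{L^2(t/2,t)}\le C(e^{-c\nu t^3}+e^{-ct})\|\phi\|.$$
By almost orthogonality again, the integral in (4.2) has squared norm at most $C\int_0^t|j(s)|^2e^{-c\nu(t-s)^3}ds$. Hence $\|P_t\phi\|\le\frac12\|\phi\|$ at $t=C\nu^{-1/3}$, and we iterate. ∎

### 4.2. A positive commutator

For $q\in\mathcal K$ and $s\ge0$ let
$$\psi_{q,s}=e^{s\ell}e_q=e_{q,qs}+\int_0^sr_q(s')\,e_{q,q(s-s')}\,ds',\qquad Q^s=\sum_{q\in\mathcal K}\int_s^\infty\psi_{q,s'}\langle\psi_{q,s'},\cdot\rangle\,ds' .$$
For a kernel $G$ and a bath variable $a$, define the density seminorm
$$|G|_{s,a}^2=N\sum_{q\in\mathcal K}\big\|\langle\psi_{q,s},G\rangle_a\big\|^2,$$
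where $\langle\cdot,\cdot\rangle_a$ is the inner product in the variable $z_a$ alone. For symmetric $G$ we drop the index $a$ and put $[G]=|G|_0+\int_0^\infty e^{-cs}|G|_s\,ds$.

Since $\psi_{q,0}=e_q$, we have, for $\Phi\in\mathcal H_m$ and $G\in\mathcal H_{m+1}$,
$$\sqrt N\,|\langle G,\mathcal T\Phi\rangle|\le C(m+1)\,|G|_0\,\|\Phi\|_1 .\tag{4.4}$$

**Lemma 4.2.** *The operators $Q^s_a$ are self-adjoint and bounded for $\|\cdot\|$ and for $\|\cdot\|_1$, uniformly in $s$ and in the level. Moreover,*
$$2N\operatorname{Re}\langle G,\mathcal A_0Q_a^sG\rangle=-|G|_{s,a}^2,\tag{4.5}$$
$$\sup_{s'}|Q_a^sG|_{s',b}\le C\sup_{s'}|G|_{s',b},\qquad \|Q^s_aG\|\le CT^{-1}\big(\sup_{s'}|G|_{s',a}+\|G\|_1\big).\tag{4.6}$$
*For symmetric $G$ we also have $|Q_a^sG|_{0,b}\le C[G]$.*

*Proof.* For $s,s'\geq0$, the plane waves satisfy
$$(e_{q,qs},(1-S)^je_{q,qs'})=e^{-|q|^2(s-s')^2/2}\times\begin{cases}1+|q|^2ss',&j=1,\\1,&j=0,\\ \int_0^1e^{-\theta|q|^2ss'}d\theta,&j=-1.\end{cases}$$
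Together with (4.3), this gives
$$|\langle\psi_{q,s},(1-S)^j\psi_{q,s'}\rangle|\le C(1+s)^j(1+s')^je^{-c|s-s'|},\qquad j=0,\pm1 .$$
By Schur's test, $H\mapsto\int H(s)\psi_{q,s}\,ds$ maps $L^2((1+s)^{2j}ds)$ boundedly to the space with squared norm $\langle\cdot,(1-S)^j\cdot\rangle$. By duality,
$$\int_0^\infty(1+s)^{2j}|\langle\psi_{q,s},\phi\rangle|^2ds\le C\langle\phi,(1-S)^j\phi\rangle .$$
These two facts give the boundedness of $Q^s$. Splitting the last integral at $s=T$ gives the second bound in (4.6). The bounds on $|Q_a^sG|_{s',b}$ follow from the case $j=0$.

Finally, $\partial_s\psi_{q,s}=\ell\psi_{q,s}$ implies $[\ell,Q^s]=-\sum_q\psi_{q,s}\langle\psi_{q,s},\cdot\rangle$. The other summands of $\mathcal A_0$ are skew and commute with $Q_a^s$. This proves (4.5). ∎

On $\mathcal H_m$ let $\mathbf Q=\frac1m\sum_{a=1}^mQ_a^s$ for $m\ge1$, and let $\mathbf Q=0$ on $\mathcal H_0$. We suppress the index $s$.

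## 5. Density estimates

### 5.1. Summing over the levels

The next lemma gains a factor $m$ over (4.4).

**Lemma 5.1.** *For $\Phi\in\mathcal H_m$ and $G\in\mathcal H_{m+1}$,*
$$\sqrt N\,\big|\langle G,\mathcal T\mathbf Q\Phi\rangle-\langle\mathbf QG,\mathcal T\Phi\rangle\big|\le C[G]\Big(\|\Phi\|_1+\sqrt{m/N}\,|\Phi|_0\Big).$$

*Proof.* Let $\mathsf c_q=\langle e_q,\cdot\rangle_{m+1}$. The difference of the two inner products equals
$$\frac1{\sqrt{m+1}}\sum_q\Big(\langle\mathsf c_qG,b_q\mathbf Q\Phi\rangle-\langle\mathsf c_qQ^s_{m+1}G,b_q\Phi\rangle-\sum_{a=1}^m\langle\mathsf c_qG,[Q^s_a,b_{a,q}]\Phi\rangle\Big).$$
The first two terms are bounded by Lemma 4.2. For the third, note that $Q^s$ acts only on the modes in $\mathcal K$. The Gaussian Poincaré inequality therefore gives
$$\|[Q_a^s,b_{a,q}]\Phi\|\le C(\|\nabla_a\Phi\|+N^{-1/2}|\Phi|_0).$$
Sum over $a$ by the Cauchy–Schwarz inequality. ∎

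**Proposition 5.2.** *Let $M\le cN$ and $g=(g_m)_{m\le M+1}$. Suppose that $|\langle g,\mathbb A\mathbf Qg_m\rangle|\le\alpha_m$ for $1\le m\le M$ and all $s\ge0$. Let $\omega_m=(1+m/p)^{-4}$ with $1\le p\le\infty$. Then*
$$\sup_s\sum_{m=1}^M\omega_m|g_m|_s^2\le C\Big(\sum_{m=1}^M\alpha_m+\sum_{m=0}^M\|g_m\|_1^2+M\omega_M|g_{M+1}|_0\|g_M\|_1\Big).$$

*Proof.* By (4.5),
$$\tfrac12|g_m|_s^2\le\alpha_m+\sqrt N\operatorname{Re}\big(\langle g_{m+1},\mathcal T\mathbf Qg_m\rangle-\langle\mathbf Qg_m,\mathcal Tg_{m-1}\rangle\big).\tag{5.1}$$
Multiply by $\omega_m$, sum, and group the two terms that couple levels $m$ and $m+1$. We have $|\omega_m-\omega_{m+1}|\le C\omega_{m+1}/(m+1)$. By (4.4) and Lemma 5.1, each group with $m<M$ is at most
$$C\omega_{m+1}[g_{m+1}]\big(\|g_m\|_1+\sqrt{m/N}\,|g_m|_0\big).$$
One term remains at $m=M$, and (4.4) bounds it.

Let $Y^2$ be the supremum to be estimated, which is finite for fixed $N$. Minkowski's inequality gives $\sum_{m\leq M}\omega_m[g_m]^2\le CY^2$. We conclude by the Cauchy–Schwarz inequality and absorption. ∎

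### 5.2. The particle system

Fix $\kappa>0$. Given $f$ with $\mathbb E|f|^2\le1$, let $h=(1+N\mathcal A-\kappa S)^{-1}f$. Then $\|h\|_1\le C_\kappa$, and for regular $F$,
$$\mathbb E\big[\bar h\,(1-N\mathcal A-\kappa S)F\big]=\mathbb E[\bar fF].\tag{5.2}$$

**Proposition 5.3.** *There is a constant $C_\kappa$ such that, for every $p\geq1$,*
$$\limsup_{N\to\infty}\ \sup_f\ \sum_{m=1}^p|h_m|_0^2\le C_\kappa .$$

*Proof.* Let $K_m=\sup_s|h_m|_s$, and take $F=W_m\mathbf Qh_m$ in (5.2). Lemma 3.2 and (4.6) show that the hypothesis of Proposition 5.2 holds for $m<m_N$, with
$$\alpha_m=C_\kappa\big(\|h_m\|_1^2+\|f_m\|^2+\beta_mT^{-1}(K_m+1)\big).$$

First we use (5.1) at a single level. By (4.4) and (4.6),
$$K_m^2\le C_\kappa m\,(1+K_m+K_{m+1}).$$
Set $y_m=\max(1,K_m/(C'_\kappa m))$ with $C_\kappa'$ large. Then $y_m\le\sqrt{y_{m+1}}$. The trivial bound gives $y_{m_N}\le\sqrt N$, and $2^{m_N/2}\ge\log N$. Hence $K_m\le C_\kappa m$ for $m\le m_N/2$.

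Now apply Proposition 5.2 with $M=\lfloor m_N/2\rfloor-1$. The sum of the $\alpha_m$ is bounded. The boundary term is $O(M^2\omega_M)$, which tends to zero for fixed $p$. Finally, $\omega_m\ge1/16$ for $m\le p$. ∎

## 6. The truncated hierarchy

For a vector field $X\in L^2(\mu;\mathbb C^d)$ let
$$\mathcal JX=\sum_qw_q\,iq\cdot X(v_0)\,e^{iq\cdot(x_1-x_0)}\in\mathcal H_1 .$$
Then $\mathcal T\phi=\mathcal J\nabla\phi$ for $\phi\in\mathcal H_0$. Let $\mathbf P$ be the projection onto the levels $1,\dots,M$. For $\operatorname{Re}\kappa>0$ define $u=\mathbf Pu$ and the operator $A_\kappa^{M,N}$ by
$$\kappa(1-S)u-\mathbf P\mathbb Au=\sqrt N\,\mathcal JX,\qquad A^{M,N}_\kappa X=\sqrt N\,\mathcal J^*u_1 .\tag{6.1}$$

The operator $\mathbf P\mathbb A\mathbf P$ is skew. The Lax–Milgram lemma, applied after truncation in $x$-frequency, gives a solution with $\|u\|_1<\infty$, and the energy identity gives uniqueness. By the resolvent identity, $u$ is holomorphic in $\kappa$.

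For real $\kappa$, the operator $A_\kappa^{M,N}$ is real, and it is nonnegative by the energy identity. It is also self-adjoint, because the reflection $x\mapsto-x$ of all positions changes the signs of $\mathbb A$ and $\mathcal J$.

### 6.1. Uniform truncation

Let $\chi_m=1-\log m/\log(M+1)$ for $1\le m\le M+1$, and let $\chi u=(\chi_mu_m)$. On the levels $m\ge1$, equation (6.1) gives
$$\sqrt N\mathcal JX+\mathbb A(\chi u)=\kappa(1-S)\chi u+\mathcal E,\qquad \mathcal E=\sqrt N\sum_{m=1}^M(\chi_m-\chi_{m+1})(\mathcal Tu_m+\mathcal T^*u_{m+1}).\tag{6.2}$$

**Proposition 6.1.** *The following bounds hold with a constant $C$ that is independent of $M$, $M'$ and $N$. It is uniform for real $\kappa\ge1$ and locally uniform for $\operatorname{Re}\kappa>0$:*
$$\sqrt{|\kappa|}\,\|u\|_1+\sup_s\Big(\sum_m|u_m|_s^2\Big)^{1/2}\le C\|X\|,\tag{6.3}$$
$$|\langle g,\mathcal E\rangle|\le\frac{C\|X\|}{\log(M+1)}\Big(\sum_{m=1}^{M+1}|g_m|_0^2+\|g_m\|_1^2\Big)^{1/2},\tag{6.4}$$
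$$\|A^{M',N}_\kappa-A_\kappa^{M,N}\|\le\frac C{\log(M+1)}\qquad(M'>M).\tag{6.5}$$

*Proof.* Let $Y$ be the supremum in (6.3). The energy identity gives $\operatorname{Re}\kappa\,\|u\|_1^2\le CY\|X\|$. Apply Proposition 5.2 with $p=\infty$, $u_0=u_{M+1}=0$ and
$$\alpha_m=C|\kappa|\|u_m\|_1^2+C\mathbf 1_{m=1}Y\|X\|.$$
We get $Y^2\le C(1+|\kappa|)\|u\|_1^2+CY\|X\|$, which proves (6.3).

Since $\chi_m-\chi_{m+1}\le1/(m\log(M+1))$, the bound (6.4) follows from (4.4) and (6.3).

For (6.5), let $g$ solve the adjoint of (6.1), truncated at level $M'$, with datum $X'$. By reflection, $g$ also satisfies (6.3). Pairing (6.2) with $g$ gives
$$\langle X',(A_\kappa^{M',N}-A_\kappa^{M,N})X\rangle=\langle g,\mathcal E\rangle .$$
Now apply (6.4). ∎

### 6.2. The Neumann series

In the rest of this section $\kappa\ge1$ is real. For $\delta\ge0$ let
$$R_\delta=\big(\delta T^2+\kappa(1-S)-N\mathcal A_0\big)^{-1}=\frac1N\int_0^\infty e^{-\delta t/T-\nu t}\,P_t^0\otimes P_t^{\otimes m}\,dt,$$
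and write $R=R_0$ and $\mathbb T=\sqrt N\,\mathbf P(\mathcal T-\mathcal T^*)\mathbf P$. Then (6.1) reads
$$u=z_0+R\mathbb Tu,\qquad z_0=\sqrt NR\mathcal JX .$$
Put $z_r=(R\mathbb T)^rz_0$, and define $z_r^\delta$ in the same way with $R_\delta$ in place of $R$.

Let $G_{\neq}$ be the part of a kernel $G$ on which some variable has nonzero $x$-frequency. For kernels that need not be symmetric, define
$$|||G|||=\sqrt\kappa\,\|G\|_1+\max_a\sup_s|G|_{s,a}+T\|G_{\ne}\|,$$
and let $\|\cdot\|_*$ be the dual norm.

**Lemma 6.2.** *At level $m$, uniformly in $\kappa\geq1$ and $\delta\geq0$,*
$$|||R_\delta F|||\le C_m\|F\|_*,\qquad \|\mathbb Tz\|_*\le C_m\kappa^{-1/2}\big(\sqrt\kappa\|z\|_1+|z|_0\big).$$

*Proof.* The second bound is (4.4). For the first, let $z=R_\delta F$. Pair the equation with $z$ and with $Q_a^sz$, and use Lemma 4.2. This gives
$$|||z|||^2\le C_m\|F\|_*|||z|||+CT^2\|z_{\ne}\|^2 .$$
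If $F=F_{\ne}$, then $\|F\|_*\le\|F\|/T$, and Lemma 4.1 gives $\|z\|\le CT^{-2}\|F\|$. So $|||R_\delta F|||\le C_m\|F\|/T$ for such $F$. The same holds for $R_\delta^*$ by reflection. By duality, $T\|(R_\delta F)_{\ne}\|\le C_m\|F\|_*$ for every $F$, and the lemma follows. ∎

Thus, for $\kappa\ge\kappa_M$, the series $u=\sum_rz_r$ converges geometrically, uniformly in $N$.

### 6.3. Absence of slow correlations

The next lemma shows that correlations do not survive beyond times of order $T$. This is the reason why the limit has no memory.

**Lemma 6.3.** *For fixed $r,M,\kappa$ and $X$,*
$$\lim_{N\to\infty}\|z_r\|=0,\qquad\lim_{\delta\to0}\limsup_{N\to\infty}|||z_r-z_r^\delta|||=0 .$$

*Proof.* For $0<\theta<1$, let $\mathsf p_a^\theta$ be the projection onto $x_a$-frequency zero and $-S_a\le\theta^2T^2$. It commutes with $R_\delta$, and
$$\|(1-\mathsf p_a^\theta)G\|\le C|||G|||/(\theta T).\tag{6.6}$$
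Let $\epsilon_r(\theta)=\limsup_N\max_a|||\mathsf p_a^\theta z_r|||$. We claim that $\epsilon_r(\theta)\to0$ as $\theta\to0$.

For $r=0$ both variables have nonzero $x$-frequency, so $\epsilon_0=0$. For the induction step we bound $\|\mathsf p_a^\theta\mathbb Tz_r\|_*$. Each term of $\mathbb T$ creates or annihilates one variable and applies $b_{i,q}$ or $b_{i,q}^*$ to another. There are four cases.

- If $a$ is the created variable, the term vanishes.
- If $a$ is not involved, $\mathsf p_a^\theta$ commutes with the term, which contributes at most $C\epsilon_r(\theta)$.
- If $a=i$ in a creation, then $\|\mathsf p_a^\theta b_{a,q}z_r\|\le C(\theta T+1)\|(z_r)_{\ne}\|$. This contributes at most $C\theta$.
- If $a=i$ in an annihilation, another variable $c$ remains, because the output has level at least $1$. Insert $1=\mathsf p_c^{\sqrt\theta}+(1-\mathsf p_c^{\sqrt\theta})$. The first part contributes at most $C\epsilon_r(\sqrt\theta)$. For the second, (6.6) gives, for any test kernel $G$,
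$$\|b_{a,q}\mathsf p_a^\theta(1-\mathsf p_c^{\sqrt\theta})G\|\le C\sqrt\theta\,|||G|||.$$

By Lemma 6.2, $\epsilon_{r+1}(\theta)\le C(\sqrt\theta+\epsilon_r(\sqrt\theta))$, which proves the claim. Together with (6.6), it gives $\|z_r\|\to0$.

For the second assertion, write
$$z_r-z_r^\delta=\delta T^2R_\delta z_r+R_\delta\mathbb T(z_{r-1}-z^\delta_{r-1}),$$
where the last term is absent for $r=0$. Consider the component of $\mathsf p_0^\theta z_r$ on which all $x$-frequencies vanish. There $\delta T^2R_\delta$ is a contraction for $|||\cdot|||$. On the complementary component of $z_r$, (6.6) and Lemma 6.2 give the bound $C\delta\theta^{-2}$. Let $N\to\infty$, then $\delta\to0$, then $\theta\to0$, and use induction on $r$. ∎

## 7. The echo diagrams

Only even values of $r$ contribute to level $1$. For $J\ge1$ set
$$a_J^{N,\delta}X=\sqrt N\,\mathcal J^*(z^\delta_{2J-2})_1 .$$

**Lemma 7.1.** *For $\delta>0$ there is a bounded matrix function $a_J^\delta(v)$ such that $a_J^{N,\delta}X\to a_J^\delta X$ in $L^2(\mu)$ for every plane wave $X=X_0e^{i\zeta\cdot v}$.*

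*Proof.* The expression is $N^{1-J}=T^{-3(J-1)}$ times a finite sum over *histories*. A history consists of $J$ creations and $J$ annihilations, separated by $2J-1$ flights. The first creation is $\mathcal J$ and the last annihilation is $\mathcal J^*$. The history records the variables and wave vectors involved. It also records which term of (4.2) is used for each bath variable in each flight.

A flight of length $t$ carries the factor $e^{-\delta t/T}$, so we may assume $t\le T\log^2T$. The friction term in (4.1) then changes frequencies by $O(T^{-1}\log^4T)$.

*Step 1: principal terms.* The state is a product of plane waves $e_{k_a,\eta_a}$, with $\sum_ak_a=0$. Up to combinatorial constants, signs, the damping factors of (4.1), and the remainders of Step 2, the rules are as follows.

- A creation by the variable $i$ gives a factor $-w_q\,q\cdot\eta_i$. It replaces $k_i$ by $k_i-q$ and adds the wave $e_{q,0}$.
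- An annihilation of the variable $j$ by the variable $i$ requires $k_j=q\in\mathcal K$. It gives the factors $(1+w_q)^{-1}e^{-|\eta_j|^2/2}$ and $-w_q\,q\cdot\eta_i$, and it replaces $k_i$ by $k_i+q$.
- A free flight replaces $\eta_a$ by $\eta_a+k_at$.
- The integral term of (4.2), which requires $k_a\in\mathcal K$, introduces a time $s$ and possibly a delay $s'$, with $s+s'\le t$. It gives a Gaussian factor in $\eta_a+k_as$, times a linear one. If there is a delay, it also gives the factor $r_{k_a}(s')$. The new frequency is $k_a(t-s-s')$.

The first creation and the last annihilation have no factor $q\cdot\eta_i$, so there are $2J-2$ such factors.

Let $\mathbf t$ be the vector of all time variables, which ranges over a polyhedral cone $\mathcal C$. Let $\Lambda\mathbf t$ collect the delays and the arguments of the Gaussian factors. Order the time variables flight by flight, placing the length $t$ of each flight last. Each $s$, each $s'$, and the length of each flight that precedes an annihilation occurs with nonzero coefficient in its own entry of $\Lambda\mathbf t$. That entry contains no later variable. Only $J-1$ flights are left over, and so
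$$\dim\ker\Lambda\le J-1.\tag{7.1}$$

Since $\sum k_a=0$, free flights preserve $\sum_a\eta_a$. Every other change in this sum is a linear function of $\Lambda\mathbf t$. The final frequency of the tagged variable is therefore $\zeta+\lambda(\Lambda\mathbf t)$ for a linear map $\lambda$. Each principal term has the form
$$e^{i\zeta\cdot v}\;T^{-(J-1)}\int_{\mathcal C}f(\Lambda\mathbf t)\,e^{iv\cdot\lambda(\Lambda\mathbf t)}\,g(\mathbf t/T)\,d\mathbf t\;X_0 .\tag{7.2}$$
Here $f$ and $g$ are continuous, decay exponentially, and do not depend on $N$ or $\zeta$. The function $g$ contains the factors $q\cdot\eta_i/T$ and all the damping factors. By (7.1) and Lemma A.1, the term (7.2) converges pointwise and boundedly in $v$. Its limit is zero if $\dim(\mathcal C\cap\ker\Lambda)<J-1$.

*Step 2: remainders.* The remaining terms come from the term $v$ in $\nabla^*$, and from the finite-rank operators $\Pi_i$ and $\Sigma^{\pm1}-1$ in $b_{i,q}$ and $b_{i,q}^*$. In each of them, one factor $q\cdot\eta_i$ is replaced by a bounded factor.

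In the first case, the wave is multiplied by a linear function of $v$. This amounts to differentiating it in $\eta$, which does not affect the bounds. In the second case, its frequency is reset to zero, at the price of a Gaussian factor in $\eta_i$. The triangular structure behind (7.1) is unchanged, so these terms are $O(T^{-1}\log^CT)$ in $L^2(\mu)$.

The same count bounds the errors made by dropping the friction shift, and by dropping $\zeta$ from $g$. Replacing $r_{k,\nu}$ by $r_k$ costs $o(1)$. ∎

**Lemma 7.2.** *For $M\ge2$, as $\delta\to0$, we have $a_1^\delta\to A_{\rm LB}$ and $a_2^\delta\to-\kappa^{-1}A_{\rm ec}$.*

*Proof.* Let
$$\Gamma_q(v)=\int_0^\infty\langle e_q,\psi_{q,t}\rangle e^{-itq\cdot v}dt,\qquad Z=\int_0^\infty e^{-s^2/2-isy}ds,\qquad y=\hat q\cdot v .$$
By (4.3), $\Gamma_q=Z/(|q|(1+w_q)\varepsilon_q)$. Also $\varepsilon_q=1+w_q(1-iyZ)$ and $\operatorname{Re}Z=\pi\mu_1(y)$. Therefore
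$$\Gamma_q+\Gamma_{-q}=2\operatorname{Re}\Gamma_q=\frac{2\pi\mu_1(\hat q\cdot v)}{|q||\varepsilon_q|^2}.\tag{7.3}$$
It follows that $a_1^\delta=\sum_qw_q^2\,q\otimes q\,\Gamma_q=A_{\rm LB}$.

*The histories that contribute for $J=2$.* Variable $1$ is created with wave vector $q$. Then variable $2$ is created, with wave vector $l$, by a variable $i\in\{0,1\}$. Let $t_1,t_2,t_3$ be the lengths of the flights. After the second flight, on $\ker\Lambda$,
$$\eta_2=lt_2,\qquad\eta_1=q(t_1+t_2)-\mathbf 1_{i=1}\,lt_2 .$$
A history contributes only if $\mathcal C\cap\ker\Lambda\ne\{0\}$.

Suppose first that variable $1$ is annihilated before variable $2$. Then $\eta_1=0$. If $t_2=0$, this forces $t_1=0$, and the last annihilation forces $t_3=0$. If $t_2>0$, it forces $i=1$ and $\hat l=\hat q$. During the last flight variable $2$ then has wave vector $l$ or $q$, so $\eta_2$ cannot return to zero. These histories do not contribute.

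Suppose next that variable $2$ is annihilated first, by a variable $i'$. Then $t_2=0$. Write $-q'$ for the new wave vector of variable $1$. The last annihilation requires $qt_1=q't_3$. Hence $\hat q=\hat q'=:e$ and $i'\ne i$. Moreover, $l=q+q'$ if $i=1$, and $l=-(q+q')$ if $i=0$.

*Evaluation.* We have
$$\langle X',a_2^{N,\delta}X\rangle=-N\langle\mathcal T\tilde z,R_\delta\mathcal Tz\rangle,\qquad z=\sqrt NR_\delta\mathcal JX,\quad\tilde z=\sqrt NR_\delta^*\mathcal JX' .$$
In the contributing histories, $s=|q|t_1$ and $|q'|t_3$ are of order $T$ and differ by $O(1)$, while $t_2=O(1)$. By (4.1)–(4.3), we may therefore replace the mode $q$ of $z$ and the mode $-q'$ of $\tilde z$ by
$$\frac{i\,w_q\,e\cdot X}{\sqrt N\,\varepsilon_q(v_1)}\,e^{iq\cdot(x_1-x_0)}\int_0^\infty e^{is\,e\cdot(v_1-v_0)}\,e^{-\frac{2\n u s^3}{3|q|}}\,ds$$
and
$$\frac{-i\,w_{q'}\,e\cdot X'}{\sqrt N\,\varepsilon_{q'}(v_1)}\,e^{-iq'\cdot(x_1-x_0)}\int_0^\infty e^{is\,e\cdot(v_1-v_0)}\,e^{-\frac{2\nu s^3}{3|q'|}}\,ds .$$
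Here we have omitted the factors that contain $\delta$. They tend to $1$, and dominated convergence applies. The product of the two expressions contains the following factors.

- The prefactors $i$ and $\overline{-i}$ give $-1$.
- The operators $b_{i,l}$ and $b_{i',l}$ give $-w_{q+q'}^2|q+q'|^2s^2$.
- Integration in $v_1$ and in the difference of the two variables $s$ sets $e\cdot v_1=e\cdot v_0$ and gives $2\pi\mu_1(e\cdot v_0)$.
- The middle flight gives $\Gamma_l(v_0)$. The two choices of $i$ add up to (7.3) at the wave vector $q+q'$.

The remaining integral is
$$\frac1N\int_0^\infty s^2\exp\Big(-\frac{2\nu}3\Big(\frac1{|q|}+\frac1{|q'|}\Big)s^3\Big)ds=\frac{|q||q'|}{2\kappa|q+q'|}.$$
Multiplying these factors, the pair $(q,q')$ contributes to $a_2^\delta$, in the limit $\delta\to0$, the matrix
$$-\frac{2\pi^2}\kappa\,(q\otimes q')\,\frac{w_qw_{q'}w_{q+q'}^2\,\mu_1(e\cdot v)^2}{|\varepsilon_{q+q'}|^2\,\varepsilon_q\overline{\varepsilon_{q'}}}.$$
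Summing and symmetrizing in $q,q'$ gives $-\kappa^{-1}A_{\rm ec}$. ∎

## 8. Proof of the main theorems

### 8.1. Construction of $A_\kappa$

Fix $M$, and let $\kappa\ge\kappa_M$. By Lemmas 6.3 and 7.1, each $a_J^{N,0}X$ converges as $N\to\infty$, first for plane waves and then for all $X$ by density. The limit operator commutes with multiplication by every $e^{i\zeta\cdot v}$. Since the Neumann series converges uniformly in $N$, we obtain
$$A_\kappa^{M,N}X\to A^M_\kappa X\ \text{ in }L^2(\mu),\qquad\|u\|\to0 .\tag{8.1}$$

By (6.3), both $u$ and $A_\kappa^{M,N}X$ are holomorphic in $\operatorname{Re}\kappa>0$ and locally bounded there, uniformly in $N$. Vitali's theorem for Hilbert-valued functions extends (8.1) to the whole half-plane. By the identity theorem, $A_\kappa^M$ still commutes with every $e^{i\zeta\cdot v}$. It is therefore multiplication by a matrix function, whose $L^\infty$ norm equals the operator norm.

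By (6.5), $A^M_\kappa$ converges in $L^\infty$ as $M\to\infty$, locally uniformly in $\kappa$. Call the limit $A_\kappa$. It is holomorphic in $\kappa$, and it is real, symmetric and nonnegative for $\kappa>0$.

### 8.2. Proof of Theorem 1.1

Fix $\kappa>0$ and $\varphi\in L^2(\mu)$, and let $\phi=(1-\mathcal G_\kappa)^{-1}\varphi$. Let $u$ solve (6.1) with $X=\nabla\phi$, and let $f,h$ be as in Section 5.2.

Test (5.2) with $F=\phi+\sum_{m=1}^M\chi_mW_mu_m$. The level $0$ component of $\mathbb A(\chi u)$ is $-\nabla^*A_\kappa^{M,N}\nabla\phi$. Lemma 3.2 and (6.2) then give
$$\big\langle h_0,(1-\kappa S+\nabla^*A^{M,N}_\kappa\nabla)\phi\big\rangle-\mathbb E[\bar f\phi]=\langle(h_m),\mathcal E\rangle+O_{\kappa,M}(\|u\|).$$
Let $N\to\infty$, and use (8.1), (6.4), (6.5) and Proposition 5.3. We obtain
$$\limsup_{N\to\infty}\ \sup_f\ \big|\mathbb E[\bar h\varphi]-\mathbb E[\bar f\phi]\big|\le\frac{C_\kappa\|\phi\|_1}{\log(M+1)} .$$
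Since $M$ is arbitrary, the left side is zero. Moreover, $\mathbb E[\bar h\varphi]=\mathbb E[\bar f\,(1-N\mathcal A-\kappa S)^{-1}\varphi]$. Hence
$$\mathbb E\big|(1-N\mathcal A-\kappa S)^{-1}\varphi-(1-\mathcal G_\kappa)^{-1}\varphi\big|^2\to0 .$$

We now use the Trotter–Kato theorem for varying spaces [EK, Chapter 1, Theorem 6.1]. It states that, for contraction semigroups, such strong convergence of the resolvents implies strong convergence of the semigroups, uniformly on bounded time intervals. It applies here because $L^2(\mu)$ embeds isometrically in $L^2$ of the Gibbs measure.

Finally, $e^{\tau\mathcal G_\kappa}\varphi\to\int\varphi\mu\,dv$ as $\tau\to\infty$, by the Gaussian Poincaré inequality. The semigroup $\mathsf S^N_t$ is a contraction that fixes constants. So the convergence is uniform on $[0,\infty)$. ∎

### 8.3. Proof of Theorem 1.2

Let $\kappa\ge1$ and $M\ge2$, and write
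$$u=z_0+z_1+z_2+z_3+(R\mathbb T)^4u .$$
The terms $z_1$ and $z_3$ have no component at level $1$. The level $1$ component of the last term involves only $u_1,\dots,u_5$. By Lemma 6.2 and (6.3), its contribution to $A_\kappa^{M,N}X$ is at most $C\kappa^{-2}\|X\|$, uniformly in $M$ and $N$.

By Lemmas 6.3, 7.1 and 7.2, the contributions of $z_0$ and $z_2$ converge to $A_{\rm LB}X$ and $-\kappa^{-1}A_{\rm ec}X$. Letting $N\to\infty$ and then $M\to\infty$ proves (1.4).

At $v=0$ we have $\varepsilon_k=1+w_k>0$. Every term of (1.3) is then a nonnegative matrix, and under the hypothesis on $\mathcal K$ at least one of them is nonzero. Since $A_{\rm ec}$ is continuous, it is nonzero in $L^\infty$.

By (1.4), $A_\kappa\ne A_{\rm LB}$ for all large $\kappa$. The holomorphic function $\kappa\mapsto A_\kappa-A_{\rm LB}$ is therefore not identically zero, and its zeros in $(0,\infty)$ are isolated. ∎

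## Appendix A. Integrals over cones

**Lemma A.1.** *Let $\mathcal C\subset\mathbb R^p$ be a closed polyhedral cone, let $\Lambda$ be a linear map, and let $r=\dim(\mathcal C\cap\ker\Lambda)$. Let $f,g$ be continuous, with $|f(y)|\le Ce^{-c|y|}$ on $\Lambda\mathcal C$ and $|g(y)|\le Ce^{-c|y|}$ on $\mathcal C$. Then*
$$T^{-r}\int_{\mathcal C}f(\Lambda\mathbf t)\,g(\mathbf t/T)\,d\mathbf t$$
*converges as $T\to\infty$. For $T\geq1$ it is bounded in terms of $\mathcal C,\Lambda,C$ and $c$.*

*Proof.* Let $E$ be the span of $\mathcal C\cap\ker\Lambda$. Write $\mathbf t=Ty+y'$ with $y\in E$ and $y'\perp E$. The expression becomes
$$\iint\mathbf 1_{\mathcal C}(Ty+y')\,f(\Lambda y')\,g(y+y'/T)\,dy\,dy' .$$
Hoffman's bound for systems of linear inequalities [H] states that $\operatorname{dist}(\mathbf t,\mathcal C\cap\ker\Lambda)\le C'|\Lambda\mathbf t|$ for $\mathbf t\in\mathcal C$. Hence $|y'|\le C'|\Lambda y'|$ on the support of the integrand, which is therefore dominated by $C''e^{-c'(|y|+|y'|)}$.

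For fixed $y$ and $y'$, each inequality that defines $\mathcal C$ is eventually true or eventually false as $T\to\infty$. So the integrand converges pointwise, and dominated convergence concludes the proof. ∎

## References

[AM] M. Avellaneda, A. Majda, *An integral representation and bounds on the effective diffusivity in passive advection by laminar and turbulent flows*, Comm. Math. Phys. 138 (1991).

[Ba] R. Balescu, *Irreversible processes in ionized gases*, Phys. Fluids 3 (1960).

[BGS] T. Bodineau, I. Gallagher, L. Saint-Raymond, *From hard sphere dynamics to the Stokes–Fourier equations: an $L^2$ analysis of the Boltzmann–Grad limit*, Ann. PDE 3 (2017).

[BL] T. Bodineau, P. Le Bris, *Linear Landau equation as a limit of a tagged particle in mean field interaction with a free gas*, arXiv:2602.16440.

[BZZ] J. Bedrossian, W. Zhao, R. Zi, *Landau damping and the long-time collisionless limit of the Vlasov–Poisson–Landau equation*, arXiv:2508.17420.

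[CLN] S. Chaturvedi, J. Luk, T. T. Nguyen, *The Vlasov–Poisson–Landau system in the weakly collisional regime*, J. Amer. Math. Soc. 36 (2023).

[D] M. Duerinckx, *On the size of chaos via Glauber calculus in the classical mean-field dynamics*, Comm. Math. Phys. 382 (2021).

[DL] M. Duerinckx, C. Le Bihan, *Lenard–Balescu thermalization: rigorous derivation from a toy model*, arXiv:2511.10778.

[DS] M. Duerinckx, L. Saint-Raymond, *Lenard–Balescu correction to mean-field theory*, Probab. Math. Phys. 2 (2021).

[Du] T. H. Dupree, *Theory of phase space density granulation in plasma*, Phys. Fluids 15 (1972).

[EK] S. Ethier, T. Kurtz, *Markov Processes: Characterization and Convergence*, Wiley, 1986.

[H] A. J. Hoffman, *On approximate solutions of systems of linear inequalities*, J. Res. Nat. Bur. Standards 49 (1952).

[HTV] I. Horváth, B. Tóth, B. Vető, *Relaxed sector condition*, Bull. Inst. Math. Acad. Sin. 7 (2012).

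[K] T. Kato, *Smooth operators and commutators*, Studia Math. 31 (1968).

[Le] A. Lenard, *On Bogoliubov's kinetic equation for a spatially homogeneous plasma*, Ann. Physics 10 (1960).

[LP] G. Laval, D. Pesme, *Breakdown of quasilinear theory for incoherent 1-D Langmuir waves*, Phys. Fluids 26 (1983).

[MV] C. Mouhot, C. Villani, *On Landau damping*, Acta Math. 207 (2011).

[SVY] S. Sethuraman, S. R. S. Varadhan, H.-T. Yau, *Diffusive limit of a tagged particle in asymmetric simple exclusion processes*, Comm. Pure Appl. Math. 53 (2000).
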